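\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tri}{\operatorname{tri}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{A product theorem with optimal exponent for linear groups}
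\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Razborov proved a product theorem with the optimal exponent for virtually
free groups. In linear groups of higher rank, beginning with $\SL_3(\ZZ)$,
product theorems only give an exponent $1+\delta$. We obtain the optimal
exponent in every finitely generated linear group, over any field. A large
finite subset $B$ satisfies $|B^l|\ge |B|^{l-\varepsilon}$, unless a bounded
power of $B\cup B^{-1}\cup\{1\}$ contains $|B|^{\delta}$ commuting elements.
This follows from an inequality of Haagerup type in which the lengths of the
group elements play no role.
\end{abstract}

\section*{Introduction}

A product theorem says that a finite subset $B$ of a group expands under
multiplication, unless an algebraic obstruction prevents it. Our subject is
the rate of this expansion in linear groups.

The rate is well understood in negative curvature. In \cite{Ra}, A.~Razborov
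proved that $|B^3|\ge |B|^2/(\log|B|)^{O(1)}$ for a subset of a virtually free
group, such as $\SL_2(\ZZ)$, which does not generate a virtually cyclic
subgroup. His main tool is a bound on the number of collisions in a product,
for sets without periodicity. For free groups, S.~Safin \cite{Sa} removed the
logarithm and treated all powers. T.~Delzant and M.~Steenbock \cite{DS}
extended these estimates to hyperbolic groups.

In \cite{Ch}, M.-C.~Chang proved that $|B^3|\gg|B|^{1+\delta}$ for the subsets
of $\SL_3(\ZZ)$ which are not concentrated on a coset of a nilpotent subgroup.
Following the work of H.~Helfgott \cite{He1,He2}, results of this kind were
obtained in all dimensions by E.~Breuillard, B.~Green and T.~Tao \cite{BGT} and
by L.~Pyber and E.~Szab\'o \cite{PS}. They describe sets which are close to
being subgroups, and $\delta$ is small. They give no structure to a set with,
say, $|B^2|=|B|^{1.9}$. To our knowledge, the problem of reaching the optimal
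exponent was open already for $\SL_3(\ZZ)$.

A related line of work starts from Haagerup's inequality \cite{Ha}, or property
of rapid decay. It gives $|B^2|\ge|B|^2/R^{O(1)}$ for the subsets of a word
ball of radius $R$, see \cite{SY}. In higher rank, it was established for
cocompact lattices in $\SL_3$ in \cite{RRS,La}. Recently Q.~Ma, S.~Tiwari and
G.~Yu \cite{MTY} proved it with a loss $e^{o(R)}$ for cocompact lattices in
reductive groups. These bounds are empty when $|B|$ is small compared with the
length of the elements of $B$, and they fail in $\SL_3(\ZZ)$.

Here we treat arbitrary finite subsets of an arbitrary finitely generated
linear group. Let $\tri(Z)$ be the largest size of a simultaneously
triangularizable subset of $Z$. We prove in Theorem~\ref{main} that, for
functions $f,g$ supported in a finite symmetric set $A$,
$$
 \|f*g\|_2^2\le C\,|A|^{\varepsilon}\,\tri(A^m)^{1+\varepsilon}\,
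 \|f\|_2^2\,\|g\|_2^2,
$$
where $C$ and $m$ depend only on the group and on $\varepsilon$. Up to
$\varepsilon$, both exponents are optimal. The product theorem
(Theorem~\ref{product}) follows at once. Two features are weaker than in the
case of free groups: the loss is $|A|^\varepsilon$ instead of a power of a
logarithm, and the obstruction is measured on a bounded power of $A$.

The proof does not use approximate groups. The group acts on a product of
symmetric spaces and buildings, seen as spaces of norms. We cut and double the
paths of a weighted Cayley graph a bounded number of times, until the hulls of
all the remaining paths contain a common point. The cost is a power of the
logarithm of the number of paths, whatever their size in the space. A hull
embeds quasi-isometrically into a Euclidean space of bounded dimension, and the
product formula shows that its partial symmetries belong to reducible
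subgroups. An entropy computation then reduces the inequality to these
subgroups, and we conclude by induction. The use of geometric centres to bound
convolutions goes back at least to \cite{CR}. The closest earlier argument is
in \cite{MTY}, where paths with a given centre are compared with the
$\ell^2$-norm of a convolution power.

\section{Basic definitions}

\subsection{Around convolution and entropy}

Let $\Gamma$ be a group. Functions on $\Gamma$ are always nonnegative and
finitely supported, and $f^*(\gamma)=f(\gamma^{-1})$. The symbol $\|\cdot\|$
denotes the $\ell^2$-norm of a function or the operator norm of a matrix. We
write $A^m$ for the set of products of $m$ elements of $A$. A subset is called
\emph{symmetric} if it is finite, contains $1$ and is stable under inversion.

\begin{definition}
For a symmetric set $A$, we let $Q(A)$ be the smallest constant such that
$\|f*g\|^2\le Q(A)\|f\|^2\|g\|^2$ for all functions $f,g$ supported in $A$.
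\end{definition}

\noindent We have $1\le Q(A)\le|A|$, and $Q(A)$ increases with $A$. Since
$\|f*g\|^2=\langle f^**f,g*g^*\rangle$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{L4}
 Q(A)=\sup_f\ \|f^**f\|^2/\|f\|^4,
\end{equation}
where $f\ne0$ is supported in $A$. Applied to $1_B*1_{B'}$, it also gives
\begin{equation}\label{CS}
 |BB'|\ge |B|\,|B'|/Q(A)\qquad\text{for } B,B'\subset A.
\end{equation}

Random variables take finitely many values. We denote by $H$ the Shannon
entropy and by $I$ the mutual information.

\begin{lemma}\label{gibbs}
Let $\mathcal Z$ be a finite set, $w:\mathcal Z\to\,]0,\infty[$ a weight and
$\phi:\mathcal Z\to\Gamma$ a map. Set
$\bar w(\gamma)=\sum_{\phi(z)=\gamma}w(z)$. For every random element $Z$ of
$\mathcal Z$,
$$ \log\|\bar w\|^2\ge 2H(Z)-H(\phi(Z))+2\,\EE\log w(Z).$$
\end{lemma}

\begin{proof}
Put $\gamma=\phi(Z)$. By Jensen's inequality,
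$H(Z\mid\gamma)+\EE\log w(Z)\le\EE\log\bar w(\gamma)$ and
$H(\gamma)+2\,\EE\log\bar w(\gamma)\le\log\|\bar w\|^2$. Add twice the first
inequality to the second.
\end{proof}

The next fact is classical for random walks \cite{KV}.

\begin{lemma}\label{concave}
For a stationary Markov chain $(x_i)$, the sequence $h_i=H(x_i\mid x_0)$ is
concave. In particular $h_r-h_{r-2}\le 2h_r/r\le 2h_1$ for $r\ge2$.
\end{lemma}

\begin{proof}
We have $h_0=0$ and
$$h_{i+1}-h_i=H(x_{i+1}\mid x_0)-H(x_{i+1}\mid x_0,x_1)
=I(x_1;x_{i+1}\mid x_0).$$
This is nonincreasing in $i$ by the data processing inequality.
\end{proof}

\subsection{Generalities about triangular sets}

Let $\KK$ be a field.

\begin{definition}
A subset of $\GL_d(\KK)$ is \emph{triangular} if it is simultaneously
triangularizable over an algebraic closure of $\KK$. For a finite set $Z$, we
let $\tri(Z)$ be the largest cardinality of a triangular subset of $Z$.
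\end{definition}

\noindent Let $P_l$ be the noncommutative polynomial
$(X_1Y_1-Y_1X_1)\cdots(X_lY_l-Y_lX_l)$.

\begin{lemma}\label{identity}
Let $B\subset\GL_d(\KK)$ and $l\ge d$. If $B$ is triangular, then $P_l$
vanishes on the algebra generated by $B$. Conversely, if $P_l$ vanishes
whenever its variables are products of at most $d^2$ elements of $B$, then $B$
is triangular.
\end{lemma}

\begin{proof}
A product of $d$ strictly triangular matrices is zero, which gives the first
assertion. For the converse we may assume that $\KK$ is algebraically closed.
The products in question span the algebra generated by $B$, and $P_l$ is
multilinear, so $P_l$ vanishes on this algebra. By Burnside's theorem it
vanishes on $M_n(\KK)$, where $n$ is the dimension of any composition factor of
$\KK^d$. As $e_{12}e_{21}-e_{21}e_{12}$ is not nilpotent, this forces $n=1$.
\end{proof}

A large triangular set produces many commuting elements, by the
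orbit-stabilizer argument familiar from \cite{He2}.

\begin{lemma}\label{commuting}
Let $B\subset\GL_d(\KK)$ be finite and triangular, and let $j=d^2+d$. Then
$(B\cup B^{-1}\cup\{1\})^{4^j}$ contains at least $|B|^{2^{-j}}$ pairwise
commuting elements.
\end{lemma}

\begin{proof}
Suppose that some $b\in B$ does not commute with all of $B$, and consider the
map $x\mapsto xbx^{-1}b^{-1}$ on $B$. Either its image or one of its fibres has
at least $|B|^{1/2}$ elements. In the first case, replace $B$ by this image:
the derived length of the generated group decreases. In the second case,
replace $B$ by $z^{-1}Z$, where $Z$ is the fibre and $z\in Z$. This set
commutes with $b$, so the dimension of the generated algebra decreases. Neither
number ever increases, and their sum is at most $j$ at the start. Hence we
reach a commuting set in at most $j$ steps.
\end{proof}

\begin{example}\label{sharp}
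Let $\gamma\ne1$ be a unipotent element of $\SL_2(\ZZ)$. Let $u_1,\dots,u_s$
freely generate a subgroup of $\SL_2(\ZZ)$, put
$U=\{1,u_1^{\pm1},\dots,u_s^{\pm1}\}$, and
$$A=\{\operatorname{diag}(\gamma^i,u)\ :\ |i|\le r,\ u\in U\}
\subset\GL_4(\ZZ).$$
For $s=2$ we have $|A^3|\le75|A|$, although $A$ generates a group with free
subgroups. So Razborov's statement does not extend as it stands. For any $s$,
we have $|A^2|\le|A|^2/r$, hence $Q(A)\ge r$. Solvable subgroups of a free
group are cyclic, so $\tri(A^m)\le(2mr+1)(2m+1)$. Thus the exponent of
$\tri(A^m)$ in our inequality cannot be smaller than $1$.
\end{example}

\section{Spaces of norms}\label{norms}

\subsection{Definitions}

In Sections~\ref{norms} and \ref{paths} we fix the following data:
\begin{itemize}
\item a global field $F$ and a finite nonempty set $S$ of places, containing
 the archimedean ones;
\item a number $q$ which bounds the size of the residue fields at the finite
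 places of $S$;
\item a group $\Gamma$ and a representation $\rho:\Gamma\to\GL_n(F)$, with
 $n\ge2$, such that the traces and determinants of all the $\rho(\gamma)$ are
 $S$-integers.
\end{itemize}
The determinants are then $S$-units. We do not assume that $\rho$ is faithful.
All constants may depend on $n$, $|S|$ and $q$. They depend on nothing else,
except for the parameters that are indicated.

\begin{definition}
A subgroup $\Lambda$ of $\Gamma$ is \emph{reducible} if $\rho(\Lambda)$ does
not span $M_n(F)$ over $F$. For a symmetric set $B$, we let $Q_\rho(B)$ be the
maximum of $Q(B\cap\Lambda)$ over the reducible subgroups $\Lambda$.
\end{definition}

We give the completion $F_v$ its usual absolute value if $v$ is archimedean,
and its normalized absolute value otherwise. The product formula reads
$\prod_v|z|_v^{d_v}=1$, where $d_v=2$ at the complex places and $d_v=1$ at the
others.

Let $X_v$ be the set of Euclidean or Hermitian norms on $F_v^n$ when $v$ is
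archimedean, and the set of ultrametric norms otherwise. It is stable under
multiplication by positive reals and under the operation
$$
 N\oplus N'=\begin{cases}(N^2+N'^2)^{1/2}&\text{if $v$ is archimedean,}\\
 \max(N,N')&\text{otherwise.}\end{cases}
$$
We endow it with the pseudometric
$$\dist(N,N')=\log\sup\frac{N}{N'}+\log\sup\frac{N'}{N},$$
and we endow $X=\prod_{v\in S}X_v$ with the maximum of these pseudometrics. The
group $\Gamma$ acts isometrically on $X$ by
$\gamma N=N\circ\rho(\gamma)^{-1}$. We fix a base point $o\in X$.

Modulo scalars, $X_v$ is the symmetric space or the Bruhat--Tits building of
$\mathrm{PGL}_n(F_v)$. We shall use two standard facts, see \cite{GI} for the
ultrametric case.
\begin{enumerate}
\item[(N1)] Any two norms of $X_v$ have a common orthogonal basis.
\item[(N2)] A ball of radius $R$ in $X$ is the union of at most $C(R)$ sets of
 diameter at most $1$.
\end{enumerate}
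The constant in (N2) is uniform because the shape of the chambers of the
building, and the number of chambers meeting a ball, are controlled by $n$, $q$
and $R$.

\subsection{Hulls}

\begin{definition}
The \emph{hull} of $N_1,\dots,N_k\in X_v$ is the set of norms
$\theta_1N_1\oplus\dots\oplus\theta_kN_k$, where the $\theta_i\ge0$ are not all
zero. The hull of $k$ points of $X$ is the product of the hulls of their
components.
\end{definition}

\noindent Hulls are $\Gamma$-equivariant, and the hull of points of a hull $K$
is contained in $K$. At the finite places they are tropical polytopes, as in
\cite{JSY}.

\begin{lemma}\label{flat}
If $K$ is the hull of $k$ points of $X$, there is a map
$\Phi:K\to\RR^{k|S|}$ such that
$$|\Phi(b)-\Phi(b')|_\infty\le\dist(b,b')\le
2|\Phi(b)-\Phi(b')|_\infty+\log k.$$
\end{lemma}

\begin{proof}
It suffices to treat one place. For $N=\bigoplus\theta_iN_i$, set
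$\varphi_i(N)=\log\inf(N/N_i)$. Then $\theta_i\le e^{\varphi_i(N)}$, hence
$$\max_i e^{\varphi_i(N)}N_i\le N\le\sqrt k\,\max_ie^{\varphi_i(N)}N_i.$$
Let $\omega$ be the oscillation in $i$ of $\varphi_i(N)-\varphi_i(N')$. The
inequalities above give $\dist(N,N')\le\omega+\log k$, and the definition of
$\varphi_i$ gives $\omega\le\dist(N,N')$. We take
$\Phi=(\varphi_i-\varphi_1)_i$.
\end{proof}

\subsection{Almost fixed segments}

Arithmetic enters through the next lemma. It is an instance of Liouville's
principle: a sufficiently accurate relation between integral matrices is exact.

\begin{lemma}\label{liouville}
There is a constant $C_0\ge1$ with the following property. If $b,b'\in X$ and
$\delta\ge0$ satisfy $\dist(b,b')\ge C_0(1+\delta)$, then the elements of
$\Gamma$ which move both $b$ and $b'$ by at most $\delta$ generate a reducible
subgroup.
\end{lemma}

\begin{proof}
Let $Z$ be the set of these elements and suppose that the conclusion fails. The
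span of $\rho(Z^i)$ grows strictly with $i$ until it is $M_n(F)$. So there is a
basis $W_1,\dots,W_{n^2}$ of $M_n(F)$ in $\rho(Z^{n^2})$. Let $J\ne0$ be its
determinant with respect to the matrix units. Conjugations have determinant $1$
on $M_n$, so $J$ can be computed in any basis of $F_v^n$. Moreover
$J^2=\pm\det(\tr W_\alpha W_\beta)$, so $J$ is an $S$-integer.

Fix $v\in S$, let $W$ be one of the $W_\alpha$, and let $N$ be $b_v$ or $b'_v$.
The operator norms relative to $N$ satisfy
$\|W\|_N\|W^{-1}\|_N\le e^{n^2\delta}$ and
$\|W^{-1}\|_N\ge|\det W|_v^{-1/n}$. Therefore
$$\|W\|_N\le e^{n^2\delta}|\det W|_v^{1/n}.$$
By (N1), choose a basis $(e_i)$ which is orthogonal for $b_v$ and $b'_v$. Order
it so that the ratios $r_i=b'_v(e_i)/b_v(e_i)$ increase. Then
$\dist(b_v,b'_v)=\log(r_n/r_1)$. Using $b_v$ for all the entries, and then
$b'_v$ for the entry $(n,1)$, we get
$$
 |W_{ij}|_v\frac{b_v(e_i)}{b_v(e_j)}\le e^{n^2\delta}|\det W|_v^{1/n},\qquad
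 |W_{n1}|_v\frac{b_v(e_n)}{b_v(e_1)}\le
 \frac{r_1}{r_n}\,e^{n^2\delta}|\det W|_v^{1/n}.
$$
Each term in the expansion of $J$ uses each position $(i,j)$ exactly once, and
the product of all the $b_v(e_i)/b_v(e_j)$ is $1$. Hence
$$
 |J|_v\le(n^2)!\;e^{n^4\delta-\dist(b_v,b'_v)}
 \prod_\alpha|\det W_\alpha|_v^{1/n}.
$$
Raise this to the power $d_v$ and multiply over $v\in S$. The left side becomes
at least $1$, and the determinants disappear because they are $S$-units. As
$\log (n^2)!\le n^4$, we obtain $\dist(b,b')\le2|S|n^4(1+\delta)$. So
$C_0=2|S|n^4+1$ is suitable.
\end{proof}

\subsection{Convolution between two hulls}

\begin{proposition}\label{twohulls}
Let $B$ be a symmetric set, $p\in X$, and let $K,K'$ be hulls of $k$ points.
Let $f,g$ be functions supported in $B$. Assume that $x^{-1}p\in K$ whenever
$f(x)\ne0$, and that $y^{-1}p\in K'$ whenever $g(y)\ne0$. Then
$$\|f^**g\|^2\le C(k)\,(1+\log|B|)\,Q_\rho(B^4)\,\|f\|^2\|g\|^2.$$
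\end{proposition}

\begin{proof}
Write $Q_*=Q_\rho(B^4)$. We first check that for all functions $f_1,g_1$
supported in $B$, every reducible subgroup $\Lambda$ and every
$\gamma_0\in B^2$,
\begin{equation}\label{coset}
 \sum_{\gamma\in\Lambda\gamma_0}(f_1^**g_1)(\gamma)^2\le
 Q_*\|f_1\|^2\|g_1\|^2.
\end{equation}
Let $x_i\in B$ represent the left cosets of $\Lambda$ which meet $B$. Define
functions on $\Lambda$ by $u_i(\lambda)=f_1(x_i\lambda)$ and
$u'_i(\lambda)=g_1(x_i\lambda\gamma_0)$. They are supported in $B^4\cap\Lambda$,
and $(f_1^**g_1)(\lambda\gamma_0)=\sum_i(u_i^**u'_i)(\lambda)$. The norm of
this sum is at most
$Q_*^{1/2}\sum_i\|u_i\|\|u'_i\|\le Q_*^{1/2}\|f_1\|\|g_1\|$, which proves
\eqref{coset}.

We may assume that $\|f\|=\|g\|=1$. Endow $\Gamma$ with the right invariant
pseudometric $\partial(x,x')=\dist(x^{-1}p,x'^{-1}p)$. We split the sum
\begin{equation}\label{sum}
 \|f^**g\|^2=\sum_{x,x',\gamma}f(x)f(x')g(x\gamma)g(x'\gamma)
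\end{equation}
according to the size of $\partial(x,x')=\partial(x\gamma,x'\gamma)$. Set
$\kappa=1/(100C_0)$, $s_0=2(1+\log k)/\kappa$ and $s_j=2^js_0$.

For $s\ge s_0$, we partition the support of $f$ into \emph{cells of scale $s$},
by pulling back a grid of cubes of side $\kappa s/4$ under
$x\mapsto\Phi(x^{-1}p)$. By Lemma~\ref{flat}, a cell has diameter at most
$\kappa s$, and it lies within distance $2s$ of at most
$D=(16/\kappa+3)^{k|S|}$ cells. We partition the support of $g$ in the same way.
The restrictions to cells are denoted $f_E$ and $g_G$. If $b\in E^{-1}p$,
$c\in G^{-1}p$ and $(f_E^**g_G)(\gamma)\ne0$, then
\begin{equation}\label{move}
 \dist(\gamma^{-1}b,c)\le2\kappa s.
\end{equation}

\smallskip\noindent\emph{The terms with $\partial(x,x')\le s_0$.}
We use the cells of scale $s_0$. Fix $E,G,b,c$ as above, and a point $b'\in X$
at distance $2C_0$ from $b$. By \eqref{move} and (N2), the support of
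$f_E^**g_G$ splits into at most $C_1(k)$ classes, on each of which
$\gamma^{-1}b$ and $\gamma^{-1}b'$ vary by at most $1$. If $\gamma,\gamma_0$
are in the same class, then $\gamma\gamma_0^{-1}$ moves $b$ and $b'$ by at most
$1$. Lemma~\ref{liouville} and \eqref{coset} give
$$\|f_E^**g_G\|^2\le C_1Q_*\|f_E\|^2\|g_G\|^2.$$
The terms under consideration add up to at most
$\sum\langle f_E^**g_G,f_{E'}^**g_{G'}\rangle$, where $E'$ is within distance
$s_0$ of $E$, and $G'$ within distance $s_0$ of $G$. This is at most
$C_1D^2Q_*$.

\smallskip\noindent\emph{The terms with $s<\partial(x,x')\le2s$, where
$s=s_j$.}
Say that two cells of scale $s$ are \emph{linked} if they contain two points
whose distance lies in $]s,2s]$. Let $(E,E')$ and $(G,G')$ be linked pairs for
$f$ and $g$ respectively. Choose $b\in E^{-1}p$ and $b'\in E'^{-1}p$ with
$\dist(b,b')>s$. If $\gamma$ and $\gamma_0$ belong to the supports of both
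$f_E^**g_G$ and $f_{E'}^**g_{G'}$, then \eqref{move} shows that
$\gamma\gamma_0^{-1}$ moves $b$ and $b'$ by at most $4\kappa s$. Since
$s\ge C_0(1+4\kappa s)$, the intersection of the two supports lies in one coset
of a reducible subgroup. By \eqref{coset},
$$\langle f_E^**g_G,f_{E'}^**g_{G'}\rangle\le
 Q_*\|f_E\|\|f_{E'}\|\|g_G\|\|g_{G'}\|.$$
So these terms add up to at most $Q_*\Sigma_j(f)\Sigma_j(g)$, where
$\Sigma_j(f)=\sum\|f_E\|\|f_{E'}\|$, the sum being over the ordered linked pairs
of scale $s_j$.

\smallskip\noindent\emph{The sum over the scales.}
Let $\mu$ be the probability measure $f^2$. The sum of $\max(\mu(E),\mu(E'))$
over the linked pairs is at most $2D$, hence by the Cauchy--Schwarz inequality
$$\Sigma_j(f)^2\le2D\sum_{(E,E')}\min(\mu(E),\mu(E')).$$
The $s_j/10$-neighbourhoods of two linked cells are disjoint. We charge the
pair to the cell whose neighbourhood has the smaller mass. For every point $z$
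of that cell, the closed balls centred at $z$ satisfy
$$\mu\big(\mathrm{Ball}(z,3s_j)\big)\ge
2\,\mu\big(\mathrm{Ball}(z,s_j/10)\big).$$
Since $s_{j+5}/10>3s_j$, this holds for at most $5\log_2(1/\mu(z))$ values of
$j$. A cell is charged at most $2D$ times at each scale. Therefore
$$\sum_j\Sigma_j(f)^2\le20D^2\sum_z\mu(z)\log_2\frac1{\mu(z)}\le
20D^2\log_2|B|.$$
The same bound holds for $g$. Thus \eqref{sum} is at most
$D^2(C_1+20\log_2|B|)\,Q_*$.
\end{proof}

\begin{corollary}\label{entropic}
With $B,p,K,K'$ as above, let $x,y$ be random elements of $B$ such that
$x^{-1}p\in K$ and $y^{-1}p\in K'$. Then
$$H(x\mid x^{-1}y)\le I(x;y)+\log\big(C(k)(1+\log|B|)Q_\rho(B^4)\big).$$
\end{corollary}

\begin{proof}
Let $f^2$ and $g^2$ be the laws of $x$ and $y$. Apply Lemma~\ref{gibbs} to
$Z=(x,y)$, with the weight $f(x)g(y)$ and the map $x^{-1}y$. We get
$$\log\|f^**g\|^2\ge2H(x,y)-H(x^{-1}y)-H(x)-H(y)=H(x\mid x^{-1}y)-I(x;y).
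\qedhere$$
\end{proof}

\section{Centred families of paths}\label{paths}

In this section $A\subset\Gamma$ is symmetric, $f\ne0$ is supported in $A$, and
$a=f^**f$. Thus $a=a^*$ and $a$ is supported in $A^2$.

A \emph{path} of length $l$ is a sequence $\pi=(y_0,\dots,y_l)$ in $\Gamma$
whose weight $w(\pi)=\prod_ia(y_{i-1}^{-1}y_i)$ is positive. The reversed path
$\bar\pi$ has the same weight. The \emph{hull} of $\pi$ is the hull of
$y_0o,\dots,y_lo$. A \emph{family} is a finite set $\cP$ of paths of the same
length. Its matrix $T_\cP$ is defined by letting $T_\cP(x,y)$ be the total
weight of the paths of $\cP$ from $x$ to $y$.

Observe that $T_{\cP}^*T_{\cP'}$ is the matrix of the family of concatenations
$\bar\pi\pi'$, where $\pi\in\cP$ and $\pi'\in\cP'$ have the same origin.
Likewise $T_\cP T_{\cP'}^*$ is the matrix of the family of concatenations
$\pi\bar\pi'$. In both cases we say that the new path \emph{is made of} $\pi$
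and $\pi'$. Its hull contains the hulls of $\pi$ and $\pi'$.

\subsection{The cutting process}

\begin{lemma}\label{cut}
Let $\cP$ be a nonempty family, $\ell\ge1+\log|\cP|$, and let $h$ be a map from
$\cP$ to a real tree. There are a point $c$ of the tree and a family $\cP'$
such that
$$\|T_{\cP'}\|\ge\frac{\|T_\cP\|^2}{300\,\ell^2},$$
and every path of $\cP'$ is made of two paths $\pi,\pi'\in\cP$ with
$c\in[h(\pi),h(\pi')]$.
\end{lemma}

\begin{proof}
Choose a nonempty subfamily $\cE\subset\cP$ which maximizes
$\|T_\cE\|\,|\cE|^{-1/\ell}$. Then $\|T_\cE\|\ge\|T_\cP\|/e$. If $\cE$ consists
of one path $\pi$, we take $\cP'=\{\bar\pi\pi\}$ and $c=h(\pi)$.

Otherwise, let $c$ be a centroid: each component of the complement of $c$
receives at most half of the elements of $\cE$. Group the elements of $\cE$ by
component, each element mapped to $c$ forming a group by itself. No group has
more than $|\cE|/2$ elements, so we can gather the groups into two subfamilies
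$\cE_1,\cE_2$ with at most $2|\cE|/3$ elements each. Then
$c\in[h(\pi),h(\pi')]$ for all $\pi\in\cE_1$ and $\pi'\in\cE_2$.

Put $T_i=T_{\cE_i}$ and $\beta=\max(\|T_1^*T_2\|,\|T_1T_2^*\|)$. By maximality
$\|T_i\|\le(2/3)^{1/\ell}\|T_\cE\|$. The Cotlar--Stein lemma
\cite[Chapter VII]{St}, for two operators, states that
$\|T_1+T_2\|\le\max_i\|T_i\|+2\sqrt\beta$. Hence
$$2\sqrt\beta\ge\big(1-(2/3)^{1/\ell}\big)\|T_\cE\|\ge
\frac{\|T_\cP\|}{3e\ell}.$$
We let $\cP'$ be the family of concatenations whose matrix realizes $\beta$,
and we use $36e^2<300$.
\end{proof}

\subsection{The recursive construction}

At an archimedean place, we apply Lemma~\ref{cut} to the coordinates of a
quadratic or Hermitian form. At a finite place, the following trees replace the
coordinate lines.

\begin{lemma}\label{tree}
Let $v$ be a finite place, $V$ a hyperplane in a finite dimensional
$F_v$-vector space $V'$, and $\nu$ an ultrametric norm on $V$. The set $\cT$ of
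ultrametric norms on $V'$ which extend $\nu$ is a real tree. Every point of a
segment $[N,N']$ of $\cT$ has the form $\max(N,\theta N')$ or
$\max(\theta N,N')$, with $0\le\theta\le1$.
\end{lemma}

\begin{proof}
Write $V'=V\oplus F_v\,e$. For $N\in\cT$, let $t$ be the distance from $e$ to
$V$, and let $z\in V$ realize it. Then $N$ is the norm
$$N_{z,t}(\xi+\lambda e)=\max\big(\nu(\xi+\lambda z),\,t|\lambda|_v\big),
\qquad \xi\in V,\ \lambda\in F_v.$$
Conversely, this formula defines an element of $\cT$ for all $z\in V$ and
$t>0$. We have $N_{z,t}=N_{z',t'}$ exactly when $t=t'\ge\nu(z-z')$. So $\cT$ is
the tree of balls, with prescribed radii, of the ultrametric space $(V,\nu)$.
The segment from $N_{z,t}$ to $N_{z',t'}$ consists of the $N_{z,s}$ with
$t\le s\le u$ and the $N_{z',s}$ with $t'\le s\le u$, where
$u=\max(t,t',\nu(z-z'))$. For $0\le\theta\le1$, the ultrametric inequality gives
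$$\max(N_{z,t},\theta N_{z',t'})=N_{z,s}\quad\text{with}\quad
s=\max\big(t,\theta t',\theta\nu(z-z')\big),$$
and $s$ takes every value in $[t,u]$. The other half of the segment is treated
symmetrically.
\end{proof}

From now on we set $L=2^{n^2|S|+1}$. For a finite set $Y\subset\Gamma$, let
$T_Y$ be the matrix $(a(x^{-1}y))_{x,y\in Y}$.

\begin{proposition}\label{centre}
Let $Y\subset\Gamma$ be finite and nonempty, and $\ell=1+(L+1)\log|Y|$. There
are a point $p\in X$ and a family $\cP$ of paths of length $L$ in $Y$ such that
$p$ belongs to the hull of every path of $\cP$, the matrix $T_\cP$ is
symmetric, and
$$\|T_\cP\|\ge\Big(\frac{\|T_Y\|}{300\,\ell^2}\Big)^{L}.$$
\end{proposition}

\begin{proof}
We start with the family of all paths of length $1$ in $Y$, whose matrix is
$T_Y$, and we treat the places of $S$ one after the other. While the place $v$
is treated, each path $\pi$ carries a \emph{mark} $N_\pi\in X_v$, which lies in
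the $v$-component of its hull. The first marks are chosen arbitrarily.

Suppose that $v$ is archimedean. The forms $N_\pi^2$ lie in a real vector space
of dimension at most $n^2$, in which we fix coordinates. Assume that their
first $i$ coordinates do not depend on $\pi$. Apply Lemma~\ref{cut} to the next
coordinate. If a new path is made of $\pi$ and $\pi'$, some convex combination
of $N_\pi^2$ and $N_{\pi'}^2$ has this coordinate equal to $c$. We take its
square root as the new mark. Now the first $i+1$ coordinates do not depend on
the path.

Suppose that $v$ is finite, and fix a complete flag $V_1\subset\dots\subset V_n$
of $F_v^n$. After rescaling, the marks have the same restriction to $V_1$.
Assume that they have the same restriction to $V_i$. Their restrictions to
$V_{i+1}$ lie in the tree of Lemma~\ref{tree}, and we apply Lemma~\ref{cut}.
If a new path is made of $\pi$ and $\pi'$, there is a norm
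$\max(N_\pi,\theta N_{\pi'})$ or $\max(\theta N_\pi,N_{\pi'})$ whose
restriction to $V_{i+1}$ is $c$. We take it as the new mark.

In both cases, after at most $n^2$ steps, all the marks are equal to one norm
$p_v$. Later steps only enlarge the hulls, so $p_v$ stays in all of them. When
all the places have been treated, the length is at most $L/2$. We then replace
the matrix $T$ of the family by $T^*T$ until the length is $L$.

Every family that occurs has at most $|Y|^{L+1}$ paths. Each step doubles the
length and replaces $\|T\|/(300\ell^2)$ by at least its square. The estimate
follows.
\end{proof}

\subsection{The entropy estimate}

Let $T$ be the operator with matrix $a(x^{-1}y)$ on $\ell^2(\Gamma)$. We set
$$t_i=\langle T^i\delta_1,\delta_1\rangle,\qquad \lambda_i=t_{i+1}/t_i.$$
Thus $t_0=1$, $t_1=\|f\|^2$ and $t_{2i}=\|a^{*i}\|^2$. Since $T$ is a positive
operator, the sequence $(\lambda_i)$ is nondecreasing. The vector $T^j\delta_1$
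is supported in $A^{2j}$, hence
\begin{equation}\label{rayleigh}
 \|T_{A^{2j}}\|\ge\lambda_{2j}.
\end{equation}

\begin{proposition}\label{key}
For all integers $j\ge1$ and $r\ge2$,
$$
 \log\frac{\lambda_{2j}^{\,2rL}}{t_{2rL}}\le
 4\min\Big(L,\frac jr\Big)\log|A|+\log Q_\rho(A^{8j})+C(j,r)\log(2+\log|A|).
$$
\end{proposition}

\begin{proof}
Apply Proposition~\ref{centre} to $Y=A^{2j}$, and put $\sigma=\|T_\cP\|$. The
matrix $T_\cP$ is symmetric with nonnegative entries, so it has a unit
eigenvector $\psi\ge0$ for the eigenvalue $\sigma$. We use the associated chain
of maximal entropy \cite{Pa}. The point $x_0$ has law $\psi^2$. Given
$x_{i-1}=x$, we choose a path $\pi_i\in\cP$ starting at $x$, a path $\pi$ ending
at $y$ having probability
$$\frac{w(\pi)\,\psi(y)}{\sigma\,\psi(x)},$$
and we let $x_i$ be the end of $\pi_i$. The chain $(x_i)$ is stationary.

Let $\omega_i=x_{i-1}^{-1}\pi_i$. Let $\Omega$ be the concatenation
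$\pi_1\cdots\pi_r$ translated by $x_0^{-1}$. It is a path from $1$ to
$\gamma=x_0^{-1}x_r$, and it determines all the $\omega_i$. The pair
$(x_0,\Omega)$ carries the same information as $(\pi_1,\dots,\pi_r)$. By
stationarity the terms in $\log\psi$ cancel in the entropy of a transition, so
$$H(x_0,\Omega)=H(x_0)+r\log\sigma-\EE\log w(\Omega).$$
Apply Lemma~\ref{gibbs} to the set of all paths of length $rL$ starting at $1$,
and to the map which gives their end. Then $\bar w=a^{*rL}$, and we get
$$\log t_{2rL}\ge2H(x_0)+2r\log\sigma-2H(x_0\mid\Omega)-H(\gamma).$$
On the other hand, $\gamma$ is a function of $\Omega$, hence
$$H(\gamma)=H(x_0,x_r)-H(x_0\mid\gamma)\le
2H(x_0)-I(x_0;x_r)-H(x_0\mid\Omega).$$
Together these give
\begin{equation}\label{defect}
 2r\log\sigma-\log t_{2rL}\le H(x_0\mid\Omega)-I(x_0;x_r).
\end{equation}

We now use the centre $p$. The point $x_1^{-1}p$ lies in the hull of
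$x_1^{-1}\pi_1$, which depends only on $\omega_1$. The point $x_{r-1}^{-1}p$
lies in the hull of $\omega_r$. So Corollary~\ref{entropic} applies to
$(x_1,x_{r-1})$ conditionally on $(\omega_1,\omega_r)$, with $B=Y$ and $k=L+1$.
Denoting by $\Theta$ the logarithmic term in that corollary, we obtain
\begin{align*}
 H(x_0\mid\Omega)=H(x_1\mid\Omega)
 &\le H(x_1\mid x_1^{-1}x_{r-1},\omega_1,\omega_r)\\
 &\le I(x_1;x_{r-1}\mid\omega_1,\omega_r)+\Theta\\
 &\le I(\pi_1;\pi_r)+\Theta\ \le\ I(x_1;x_{r-1})+\Theta .
\end{align*}
The last two inequalities are the chain rule and the Markov property. With the
notation of Lemma~\ref{concave}, the right side of \eqref{defect} is therefore
at most $h_r-h_{r-2}+\Theta$.

We have $h_r\le\log|Y|\le2j\log|A|$. We also have $h_1\le2L\log|A|$, because
$x_0^{-1}x_1\in A^{2L}$. So Lemma~\ref{concave} gives
$$h_r-h_{r-2}\le4\min(L,j/r)\log|A|.$$
Finally, $\log\sigma\ge L\log\lambda_{2j}-L\log(300\ell^2)$ by
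Proposition~\ref{centre} and \eqref{rayleigh}, where
$\ell\le1+2j(L+1)\log|A|$. Inserting these bounds in \eqref{defect} proves the
proposition.
\end{proof}

\section{The product theorem for linear groups}

We can now prove the inequality announced in the introduction.

\begin{theorem}\label{main}
Let $\KK$ be a field, $\Gamma$ a finitely generated subgroup of $\GL_d(\KK)$,
and $\varepsilon>0$. There are $C,m\ge1$ such that every symmetric set
$A\subset\Gamma$ satisfies
$$Q(A)\le C\,|A|^{\varepsilon}\,\tri(A^m)^{1+\varepsilon}.$$
\end{theorem}

\begin{proof}
The argument is an induction on the dimension of the algebra spanned by the
group. We first establish the inductive step. We then carry out the induction
over the rings $\ZZ[1/N]$ and $\FF_p[t]$, and we finally reduce the general case
to these rings.

\medskip\noindent\textbf{First part of the proof.}
In the setting of Section~\ref{norms}, we show that for every $\eta>0$ there
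are constants $C(\eta)$ and $m_0(\eta)$ such that
\begin{equation}\label{step}
 Q(A)\le C\,|A|^{\eta}\,Q_\rho(A^{m_0})^{1+\eta}.
\end{equation}
Choose integers $M\ge\max(2,16/\eta)$ and $J_0$ with
$\log J_0\ge32L^2M/\eta$. Set $J=LMJ_0$ and $m_0=8J$. Fix $f\ne0$ supported in
$A$, and keep the notation of Section~\ref{paths}. For $j,r\le J$, the last two
terms of Proposition~\ref{key} add up to at most
$$\Xi=\log Q_\rho(A^{m_0})+C'(\eta)\log(2+\log|A|).$$
The numbers $c_i=\log(\lambda_{2J}/\lambda_i)$, for $0\le i\le2J$, are
nonnegative, and
$$c_0+\dots+c_{l-1}=\log\big(\lambda_{2J}^{\,l}/t_l\big).$$

We use Proposition~\ref{key} twice. With $j=J$ and $r=J/L$, it gives
$$c_0+\dots+c_{2J-1}\le4L\log|A|+\Xi.$$
Since $\sum_{j\le J_0}1/j\ge\log J_0$, there is an integer $j\in[1,J_0]$ such
that
$$j\,c_{2j}\le\frac{4L\log|A|+\Xi}{\log J_0}.$$
We apply the proposition again with this $j$ and $r=Mj$, so that $rL\le J$. Its
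left side is
$$c_0+\dots+c_{2rL-1}-2rL\,c_{2j}\ \ge\ c_0-2LM\,j\,c_{2j}.$$
Consequently
$$
 c_0\le\frac4M\log|A|+\Xi+\frac{2LM(4L\log|A|+\Xi)}{\log J_0}
 \le\frac\eta2\log|A|+(1+\eta)\,\Xi.
$$
But $c_0\ge\log(\lambda_1/\lambda_0)=\log(\|f^**f\|^2/\|f\|^4)$. The term in
$\log(2+\log|A|)$ is at most $\frac\eta2\log|A|$ plus a constant. So
\eqref{step} follows from \eqref{L4}.

\medskip\noindent\textbf{Second part of the proof.}
Let $R$ be $\ZZ[1/N]$ or $\FF_p[t]$, let $k$ be its field of fractions, and fix
$d$. We prove the following by induction on $e\le d^2$. For each
$\varepsilon>0$, the inequality of the theorem holds, with the same $C$ and
$m$, for all subgroups $\Gamma\subset\GL_d(R)$ whose linear span $k\Gamma$ has
dimension at most $e$.

If $\Gamma$ is triangular, then $Q(A)\le|A|=\tri(A)$. This covers $e=1$.
Suppose that $\Gamma$ is not triangular. Then its action on some composition
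factor $V$ of $k^d$ is not commutative. Indeed, otherwise all the $XY-YX$ would
be strictly block triangular, and Lemma~\ref{identity} would apply.

Let $F\supset k$ be a maximal subfield of the division algebra
$\operatorname{End}_{k\Gamma}(V)$. Then $[F:k]\le d$, and $V$ is a simple
$F\Gamma$-module with commutant $F$. By the density theorem, we get a
representation $\rho:\Gamma\to\GL_n(F)$ whose image spans $M_n(F)$, and
$2\le n\le d$. Let $S$ be the set of places of $F$ at which $R$ is unbounded.
Each $\rho(\gamma)$ is annihilated by the characteristic polynomial of $\gamma$,
so its trace and determinant are $S$-integers. Both $|S|$ and $q$ are bounded
in terms of $R$ and $d$. Hence \eqref{step} holds with constants depending only
on $R$, $d$ and $\eta$.

We may assume that $\varepsilon\le1$, and we take $\eta=\varepsilon/3$. A
reducible subgroup $\Lambda$ satisfies $k\Lambda\ne k\Gamma$. The induction
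hypothesis, used with $\eta/m_0$ in place of $\varepsilon$, gives $C_1$ and
$m_1$ such that
$$Q(A^{m_0}\cap\Lambda)\le C_1|A|^{\eta}\tri(A^{m_0m_1})^{1+\eta}$$
for all these subgroups. Together with \eqref{step}, this yields
$$Q(A)\le C_2\,|A|^{2\eta+\eta^2}\tri(A^{m_0m_1})^{1+2\eta+\eta^2}.$$
As $2\eta+\eta^2\le\varepsilon$, the induction is complete.

\medskip\noindent\textbf{Third part of the proof.}
We use a specialization, as is usual in questions of growth \cite{EMO}. The
group $\Gamma$ of the theorem lies in $\GL_d(\cR)$ for a finitely generated
domain $\cR\subset\KK$. By Noether normalization, after inverting an integer in
characteristic zero, $\cR$ is generated by some number $r$ of elements as a
module over a polynomial subring
$$\cR_0=\ZZ[1/N][Z_1,\dots,Z_s]\quad\text{or}\quad
\cR_0=\FF_p[Z_1,\dots,Z_s].$$
Let $R$ be $\ZZ[1/N]$ or $\FF_p[t]$ accordingly. Let $C$ and $m\ge2$ be
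constants given by the second part, valid for $\GL_{d'}(R)$ for all $d'\le dr$.

A nonzero $z\in\cR$ is integral over $\cR_0$, so it divides a nonzero
$z_0\in\cR_0$. As $R$ is infinite, some homomorphism $\cR_0\to R$ does not kill
$z_0$. It extends to a homomorphism from $\cR$ to an algebraic closure of $k$,
which does not kill $z$. The $R$-algebra generated by the image is torsion free
and generated by $r$ elements as a module, hence free of rank at most $r$. Take
for $z$ a product of nonzero entries of given matrices. We see that for any
finite set of nonzero matrices of $M_d(\cR)$, there is a unital ring
homomorphism $\varphi:M_d(\cR)\to M_{d'}(R)$, with $d'\le dr$, which kills none
of them.

Given $A$, we apply this to the differences of distinct elements of $A^m$, and
to the nonzero values of $P_{dr}$ with variables in $A^{md^2}$. Then $\varphi$
is injective on $A^m$, so $Q(\varphi(A))=Q(A)$. By Lemma~\ref{identity}, a
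subset of $A^m$ with triangular image is triangular. Hence
$\tri(\varphi(A)^m)\le\tri(A^m)$, and the inequality for $\varphi(A)$ implies
the inequality for $A$.
\end{proof}

\begin{remark}
The constants depend on $\Gamma$ through the number of places and their residue
fields. The proof therefore does not give constants valid for all finite
subsets of $\GL_d(\QQ)$ at once. It also does not show that $\tri(A^m)$ can be
replaced by the largest intersection of $A$ with a coset of a triangular
subgroup.
\end{remark}

\subsection*{Product sets}

We end with the consequence for the cardinality of product sets. By
Example~\ref{sharp}, the first assertion is optimal for $l=2$, up to
$\varepsilon$.

\begin{theorem}\label{product}
Let $\Gamma$ be a finitely generated linear group, $l\ge2$ and $\varepsilon>0$.
There are $C,m\ge1$ and $\delta>0$ such that the following hold for every
finite nonempty set $B\subset\Gamma$, with $A=B\cup B^{-1}\cup\{1\}$.
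\begin{enumerate}
\item We have
$$|B^l|\ge\frac{|B|^{\,l-\varepsilon}}{C\,\tri(A^m)^{\,l-1+\varepsilon}}.$$
\item If $|B|\ge C$, then either $|B^l|\ge|B|^{l-\varepsilon}$, or $A^m$
 contains at least $|B|^\delta$ pairwise commuting elements.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{CS}, we have $|B^l|\ge|B|^l/Q(A^l)^{l-1}$. Since
$|A^l|\le(3|B|)^l$, the first assertion follows from Theorem~\ref{main},
applied to $A^l$ with $\varepsilon/l^2$ in place of $\varepsilon$.

For the second, we may assume that $\varepsilon\le1$. Let $m'$ be given by the
first assertion for $\varepsilon/2$. If $|B|$ is large enough and
$|B^l|<|B|^{l-\varepsilon}$, then $\tri(A^{m'})\ge|B|^{\varepsilon/(4l)}$. We
conclude with Lemma~\ref{commuting}, after enlarging $C$ and $m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT} E.~Breuillard, B.~Green, and T.~Tao.
Approximate subgroups of linear groups.
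\emph{Geom. Funct. Anal.}, 21:774--819, 2011.

\bibitem{Ch} M.-C.~Chang.
Product theorems in $\SL_2$ and $\SL_3$.
\emph{J. Inst. Math. Jussieu}, 7:1--25, 2008.

\bibitem{CR} I.~Chatterji and K.~Ruane.
Some geometric groups with rapid decay.
\emph{Geom. Funct. Anal.}, 15:311--339, 2005.

\bibitem{DS} T.~Delzant and M.~Steenbock.
Product set growth in groups and hyperbolic geometry.
\emph{J. Topol.}, 13:1183--1215, 2020.

\bibitem{EMO} A.~Eskin, S.~Mozes, and H.~Oh.
On uniform exponential growth for linear groups.
\emph{Invent. Math.}, 160:1--30, 2005.

\bibitem{GI} O.~Goldman and N.~Iwahori.
The space of $p$-adic norms.
\emph{Acta Math.}, 109:137--177, 1963.

\bibitem{Ha} U.~Haagerup.
An example of a non nuclear $C^*$-algebra, which has the metric approximation
property.
\emph{Invent. Math.}, 50:279--293, 1979.

\bibitem{He1} H.~A.~Helfgott.
Growth and generation in $\SL_2(\ZZ/p\ZZ)$.
\emph{Ann. of Math.}, 167:601--623, 2008.

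\bibitem{He2} H.~A.~Helfgott.
Growth in $\SL_3(\ZZ/p\ZZ)$.
\emph{J. Eur. Math. Soc.}, 13:761--851, 2011.

\bibitem{JSY} M.~Joswig, B.~Sturmfels, and J.~Yu.
Affine buildings and tropical convexity.
\emph{Albanian J. Math.}, 1:187--211, 2007.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik.
Random walks on discrete groups: boundary and entropy.
\emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem{La} V.~Lafforgue.
A proof of property (RD) for cocompact lattices of $\SL(3,\RR)$ and
$\SL(3,\mathbb C)$.
\emph{J. Lie Theory}, 10:255--267, 2000.

\bibitem{MTY} Q.~Ma, S.~Tiwari, and G.~Yu.
Decay rate and the Baum--Connes conjecture for high rank cocompact lattices.
Preprint, arXiv:2612.24252, 2026.

\bibitem{Pa} W.~Parry.
Intrinsic Markov chains.
\emph{Trans. Amer. Math. Soc.}, 112:55--66, 1964.

\bibitem{PS} L.~Pyber and E.~Szab\'o.
Growth in finite simple groups of Lie type.
\emph{J. Amer. Math. Soc.}, 29:95--146, 2016.

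\bibitem{RRS} J.~Ramagge, G.~Robertson, and T.~Steger.
A Haagerup inequality for $\widetilde A_1\times\widetilde A_1$ and
$\widetilde A_2$ buildings.
\emph{Geom. Funct. Anal.}, 8:702--731, 1998.

\bibitem{Ra} A.~A.~Razborov.
A product theorem in free groups.
\emph{Ann. of Math.}, 179:405--429, 2014.

\bibitem{Sa} S.~R.~Safin.
Powers of subsets of free groups.
\emph{Sb. Math.}, 202:1661--1666, 2011.

\bibitem{SY} M.~Saks and G.~Yehuda.
Growth of approximate groups in hyperbolic groups.
Preprint, arXiv:2606.13632, 2026.

\bibitem{St} E.~M.~Stein.
\emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory
Integrals}.
Princeton Univ. Press, 1993.

\end{thebibliography}

\end{document}
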